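\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Singular soap bubbles and aspherical manifolds]{Singular soap bubbles and aspherical manifolds with arbitrary ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $n\geq 3$, the connected sum of a closed aspherical $n$-manifold with an arbitrary manifold has no complete metric of positive scalar curvature. We also allow the aspherical summand to be open. Positive scalar curvature then forces its fundamental group to have homological dimension at most $n-2$, and uniformly positive scalar curvature forces at most $n-3$. Both bounds are attained.

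We also prove Gromov's non-compact domination conjecture in all dimensions $n\geq 3$.

The main tool is a smoothing of singular $\mu$-bubbles that keeps both their mean curvature bound and a sharp trace inequality. For the results on aspherical manifolds, we combine it with the recent Urysohn width theorem of OpenAI.
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is the following theorem. It was proved for $n=4,5$ by O.\ Chodosh and C.\ Li, independently for $n=5$ by M.\ Gromov, and recently in all dimensions in preprints of OpenAI.

\begin{theo}[\cite{CL,Gromov5,OAIiness,OAIwidth}]\label{thm.closed}
A closed aspherical manifold of dimension $n\geq 4$ carries no metric of positive scalar curvature.
\end{theo}

Chodosh--Li \cite{CL} also showed that $T^n\# X$ has no complete metric of positive scalar curvature when $n\leq 7$ and $X$ is arbitrary. We give a common extension of these two results, in which the dimension is unrestricted and neither summand needs to be compact.

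Manifolds are smooth and have no boundary unless we say otherwise. A \emph{domain} is a compact smooth submanifold of codimension zero. Mean curvature is taken with respect to the outward normal, so that it is positive for a Euclidean ball.

\subsection{Aspherical manifolds}
The homological dimension $\hd\Gamma$ of a group $\Gamma$ is the supremum of those $k$ for which $H_k(\Gamma;A)\neq 0$ for some $\Gamma$-module $A$. If $N^n$ is aspherical, then $\hd\pi_1(N)\leq n$, with equality exactly when $N$ is closed.

\begin{theo}\label{thm.main}
Let $N$ and $X$ be connected $n$-manifolds, $n\geq 3$, each of which may be compact or not. Suppose that $N$ is aspherical and that $g$ is a complete metric on $N\# X$.
\begin{enumerate}
\item If $R_g>0$, then $\hd\pi_1(N)\leq n-2$.
\item If $R_g\geq 1$, then $\hd\pi_1(N)\leq n-3$.
\item If $R_g\geq 0$ and $\hd\pi_1(N)\geq n-1$, then $g$ is flat.
\end{enumerate}
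\end{theo}

The manifolds $T^{n-2}\times\RR^2$ and $T^{n-3}\times\RR^3$ show that (1) and (2) are optimal for every $n$. Taking $N$ closed gives the following.

\begin{coro}\label{coro.sum}
If $N^n$ is closed and aspherical, $n\geq 3$, and $X^n$ is arbitrary, then $N\# X$ has no complete metric of positive scalar curvature. Every complete metric on it with non-negative scalar curvature is flat.
\end{coro}

For $n\leq 5$, Corollary \ref{coro.sum} is due to Chodosh--Li--Liokumovich \cite{CLL} and Chen--Chu--Zhu \cite{CCZ}. For closed $X$ it follows from \cite{OAIiness}. For $n=6,7$ it follows by combining \cite{OAIiness} with a result of S.\ Chen \cite{Chen} discussed below. For tori and enlargeable manifolds in higher dimensions, see \cite{SY,WangZhang,BiZhu}. To our knowledge the general case is new for $n\geq 8$.

For open $N$, Theorem \ref{thm.main} appears to be new in every dimension $n\geq 4$, even when $X=S^n$. Earlier results concern special classes of manifolds: products with enlargeable manifolds \cite{GL83}, locally symmetric spaces \cite{BW}, and aspherical manifolds with two ends when $n\leq 5$ \cite{HeZhu}.

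One would like to know whether an aspherical $N^n$ with a complete metric of positive scalar curvature can always be deformed into its $(n-2)$-skeleton (cf.\ \cite[\S 4.7, Question 7]{Four}). This is the bound $\cd\pi_1(N)\leq n-2$ on the cohomological dimension. Countable groups satisfy $\cd\leq\hd+1$, and groups of type $FP_\infty$ satisfy $\cd=\hd$ \cite[Theorem 4.6]{Bieri}. So Theorem \ref{thm.main} gives a positive answer if $N$ has the homotopy type of a finite complex, and also if $R_g\geq 1$. We do not settle the remaining case, in which $\inf R_g=0$, $\hd\pi_1(N)=n-2$ and $\cd\pi_1(N)=n-1$.

\subsection{Domination with arbitrary ends}
Our second result reduces questions about complete manifolds to questions about closed ones.

\begin{theo}\label{thm.double}
Let $(Y^n,g)$, $n\geq 3$, be complete, connected and non-compact, with $R_g>0$. Every compact subset of $Y$ lies in the interior of a domain $D$ on which some metric conformal to $g$ has positive scalar curvature and strictly mean convex boundary. In particular, the double of $D$ admits a metric of positive scalar curvature.
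\end{theo}

For orientable $Y$ and $n\leq 7$, such domains were found by S.\ Chen \cite[\S 2]{Chen}, who doubled them to give a new proof of the theorem of \cite{CCZ}. Her argument builds on that of Z.\ Wang and J.\ Zhu \cite{WZ1}, who showed that the minimizing property of a smooth $\mu$-bubble controls the conformal Laplacian of the region it bounds. Wang--Zhu have since extended their main theorem to all dimensions \cite{WZ2}, but it assumes a quadratic lower bound on the scalar curvature at infinity. Our contribution to Theorem \ref{thm.double} is the case $n\geq 8$, where $\mu$-bubbles can be singular.

Suppose that $Y$ is oriented, $Z$ is a connected CW complex, and $f:Y\to Z$ is locally constant outside a compact set. For a large domain $D$ the set $f(\partial D)$ is finite. Thus $f_*[D,\partial D]$ defines a class $f_*[Y]\in H_n(Z;\ZZ)$, which does not depend on $D$.

\begin{coro}\label{coro.dom}
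In this situation, suppose that $Y^n$, $n\geq 3$, is connected and has a complete metric of positive scalar curvature. Then there are a closed oriented manifold $W^n$ of positive scalar curvature and a map $F:W\to Z$ with $F_*[W]=f_*[Y]$.
\end{coro}

If $Z$ is a closed oriented manifold or pseudomanifold, this is Gromov's non-compact domination conjecture \cite[\S 4.7]{Four}. (A map to $Z$ that extends continuously over the ends of $Y$ is uniformly close to one that is locally constant at infinity.) If $Z$ is aspherical, Corollary \ref{coro.dom} and the rational inessentiality theorem \cite[Theorem 1.1]{OAIiness} show that $f_*[Y]$ is torsion.

Theorem \ref{thm.double} and Corollary \ref{coro.dom} use only classical results. Theorem \ref{thm.main} uses in addition one theorem from the preprint \cite{OAIwidth}, which we quote as Theorem \ref{thm.width} and do not reprove.

\subsection{Idea of the proofs of Theorem \ref{thm.main} and Theorem \ref{thm.double}}
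Let $\Omega$ minimize $P(\Omega)+\int_\Omega h$, where $P$ denotes perimeter. Its boundary has mean curvature $-h$, and comparison with subsets of $\Omega$ gives
\[
\int_{\partial\Omega}\psi\leq\int_\Omega\big(|\nabla\psi|-h\psi\big)\qquad\text{for }\psi\geq 0.
\]
If $\partial\Omega$ is smooth, the choice $\psi=h^+\varphi^2$ absorbs the negative part of the mean curvature into the conformal Laplacian. This is a dual form of the calibration argument in \cite{WZ1,Chen}.

If $\partial\Omega$ is singular, one can move it inwards by a small distance and round off the corners, as in Gromov's work \cite{PS}. This keeps the lower bound on the mean curvature, but gives no control of the trace inequality near the singular set. We therefore move the boundary by a \emph{variable} distance. Let $S_\sigma$ be the set where $\partial\Omega$ fails to be regular at scale $\sigma$. It has high codimension, so there is a function $v=O(\sigma^2)$ whose Hessian has large trace on every hyperplane near $S_\sigma$, and almost non-negative trace elsewhere. We move the boundary by $\sigma^{3/2}+v$. Away from $S_\sigma$, this is much less than the regularity scale, and the trace inequality survives. Near $S_\sigma$, the mean curvature becomes large and positive, and it pays for the error in the trace inequality.

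For Theorem \ref{thm.main}, we show that a closed $n$-manifold of positive scalar curvature cannot carry a top-dimensional homology class of a group of homological dimension $n-1$ or $n$. Part (1) follows by doubling a domain that contains such a class. For (2), we drag an $(n-2)$-cycle to infinity and double the part of its track that lies in a distant band.

Section \ref{sec.top} contains the topological input. Section \ref{sec.bubble} treats $\mu$-bubbles and their singular sets, and Section \ref{sec.smooth} gives the smoothing. Theorem \ref{thm.double} and Corollary \ref{coro.dom} are proved in Section \ref{sec.double}, and Theorem \ref{thm.main} in Section \ref{sec.main}. Section \ref{sec.compl} applies the method to complements of closed sets in aspherical manifolds.

\section{Topological preliminaries}\label{sec.top}

\begin{theo}[{\cite[Theorem 1.1]{OAIwidth}}]\label{thm.width}
For each $m\geq 4$ there is $C_m<\infty$ such that every complete connected Riemannian $m$-manifold with $R\geq 1$ has a continuous map to a simplicial complex of dimension at most $m-2$, all of whose fibers have diameter at most $C_m$.
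\end{theo}

For a group $G$ and an abelian group $I$, let $I^G$ be the coinduced module of all functions $G\to I$.

\begin{lemm}\label{lemm.coind}
Suppose that $\hd G\leq k$ and that $A$ is a $G$-module. There are a divisible abelian group $I$ and an embedding $A\to I^G$ that is injective on $H_k(G;\cdot)$. If $\tilde Q\to Q$ is a principal $G$-cover of a finite complex, then there is a natural isomorphism
\[
H_k(Q;I^G)=\Hom(H^k_c(\tilde Q;\ZZ),I).
\]
\end{lemm}
\begin{proof}
Embed the abelian group $A$ in a divisible group $I$, and send $a$ to the function $\gamma\mapsto\gamma a$. This is injective on $H_k$ because $H_{k+1}(G;I^G/A)=0$. Chains on $Q$ with coefficients in $I^G$ are arbitrary $I$-valued chains on $\tilde Q$, that is, elements of $\Hom(C_c^*(\tilde Q;\ZZ),I)$. The functor $\Hom(\cdot,I)$ is exact, and the last assertion follows.
\end{proof}

The next proof uses the standard method of extending maps over skeleta in a uniformly contractible space (cf.\ \cite{Filling}).

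\begin{prop}\label{prop.vanish}
Let $W^m$, $m\geq 3$, be a closed manifold of positive scalar curvature. Let $B$ be a connected, countable, finite-dimensional aspherical complex with $\hd\pi_1(B)\leq k$, where $k\geq m-1$. Then every map $F:W\to B$ induces zero on $H_k(\cdot\,;A)$, for every local system $A$ on $B$.
\end{prop}
\begin{proof}
The cross product with $[S^1]$ is injective. Replacing $(W,B,k)$ by $(W\times S^1,B\times S^1,k+1)$, we may thus assume that $m\geq 4$. We may also assume that $R\geq 1$ on $W$. After thickening $B$, we can take it to be a triangulated complete Riemannian manifold, and $F$ to be smooth.

Let $\tilde B$ be the universal cover and let $\tilde F:\tilde W\to\tilde B$ be its pullback. Then $\tilde F$ is proper and Lipschitz, and $\pi_1(B)$ acts cocompactly on its image. Since $\tilde B$ is contractible, we obtain:
\begin{itemize}
\item[($*$)] for each $r$ there is $r'$ such that $B_r(x)$ contracts in $B_{r'}(x)$ for all $x\in\tilde F(\tilde W)$.
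\end{itemize}

We claim that there is $L$ with the following property. For every domain $E\subset\tilde W$, there are a simplicial surjection $p:E\to P$ onto a finite complex of dimension at most $m-2$, a map $j:P\to\tilde B$, and a homotopy from $\tilde F|_E$ to $j\circ p$ in which the track of each $x$ stays within distance $L$ of $\tilde F(x)$.

Apply Theorem \ref{thm.width} to each component of $\tilde W$, and restrict the resulting map to $E$. By compactness, all sufficiently small sets have preimages of diameter at most $C_m+1$ in $E$. Subdivide the target finely and take a simplicial approximation $p$, using a triangulation of $E$ of mesh at most $1$. Then the preimage of each closed simplex has diameter at most $C_m+1$. Put $P=p(E)$. For each vertex $\nu$ of $P$, choose $x_\nu\in p^{-1}(\nu)$ and set $j(\nu)=\tilde F(x_\nu)$. The vertices of each simplex of $P$ are sent into a ball of bounded radius, so ($*$) extends $j$ skeleton by skeleton, with bounded images of simplices. For each simplex $\tau$ of $E$, the sets $\tilde F(\tau)$ and $j(p(\tau))$ now lie in a common ball of bounded radius. So ($*$) gives the homotopy in the same way, over the cells $\tau\times[0,1]$. None of the bounds depends on $E$, and the claim follows.

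Let $Q\subset B$ be a finite subcomplex that contains the closed $L$-neighborhood of $F(W)$. By Lemma \ref{lemm.coind}, it suffices to show that
\[
\tilde F^*:H^k_c(\tilde Q;\ZZ)\to H^k_c(\tilde W;\ZZ)
\]
is zero. A class on the left comes from some $\xi\in H^k(\tilde Q,\tilde Q\setminus T)$ with $T$ compact. Choose $E$ so that $\dist(\tilde F(x),T)>L$ for $x\notin\mathring E$. The pullback of our class is then the image of $\tilde F^*\xi\in H^k(E,\partial E)$. The homotopy keeps $\partial E$ away from $T$, so $\tilde F^*\xi=p^*j^*\xi$. Finally, $j^*\xi\in H^k(P,p(\partial E))=0$, because $k>m-2$.
\end{proof}

\section{Singular $\mu$-bubbles}\label{sec.bubble}

Let $(V^n,g)$ be a compact manifold with boundary. Let $h\in C^\infty(\mathring V)$ tend to $+\infty$ at $\partial V$, and let $K\subset\{h<0\}$ be compact. For Caccioppoli sets $E\Subset\mathring V$, put
\[
\cA(E)=P(E)+\int_E h.
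\]

\subsection{Existence and regularity}
The following barrier argument is the usual one (cf.\ \cite[\S 3.1]{CL}).

\begin{prop}\label{prop.exist}
After decreasing $h$ on a compact subset of $\{h<0\}$, there is a minimizer $\Omega\Subset\mathring V$ of $\cA$ that contains a neighborhood of $K$.
\end{prop}
\begin{proof}
Choose a domain $K'\subset\{h<0\}$ with $K$ in its interior. Put $V_\tau=\{\dist(\cdot,\partial V)\geq\tau\}$. Choose a smooth vector field $\eta$ with $|\eta|\leq 1$ that equals the outward unit normal along $\partial K'$, and along $\partial V_\tau$ for all small $\tau$. Decrease $h$ so that $h<-|\Div\eta|$ on $K'$. Fix $\tau$ so small that $h>|\Div\eta|$ outside $V_\tau$. The divergence theorem gives
\begin{align*}
\cA(E\cup K')&\leq\cA(E)+\int_{K'\setminus E}(\Div\eta+h)\leq\cA(E),\\
\cA(E\cap V_\tau)&\leq\cA(E)-\int_{E\setminus V_\tau}(\Div\eta+h)\leq\cA(E).
\end{align*}
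So there is a minimizing sequence of sets between $K'$ and $V_\tau$, and BV compactness gives a minimizer.
\end{proof}

Fix such an $\Omega$. We take it to be open, with $\partial\Omega$ equal to the support of its perimeter measure. We use the following standard facts \cite{Giusti,Maggi,Simon,Tam}.
\begin{itemize}
\item[(R1)] Outside a closed singular set, $\partial\Omega$ is a smooth hypersurface with $H=-h$. A point of $\partial\Omega$ is regular if a small geodesic ball contained in $\Omega$ touches it, since the tangent cone then lies in a half-space and is a hyperplane.
\item[(R2)] If $y_k\in\partial\Omega$ and $\rho_k\to 0$, the rescalings of $\Omega$ by $\rho_k^{-1}$ about $y_k$ subconverge to a perimeter minimizer $\Omega_\infty\subset\RR^n$. The boundaries converge locally in Hausdorff distance, and smoothly as single graphs near regular points of $\partial\Omega_\infty$. The singular set of $\partial\Omega_\infty$ has Hausdorff dimension at most $n-8$. There are no singular points when $n\leq 7$.
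\end{itemize}

If $U\subset\Omega$ is a Caccioppoli set, then $P(\Omega\setminus U)=P(\Omega)+P(U)-2\cH^{n-1}(\partial^*U\cap\partial^*\Omega)$. Hence $\cA(\Omega)\leq\cA(\Omega\setminus U)$ reads
\begin{equation}\label{eq.onesided}
2\cH^{n-1}(\partial^*U\cap\partial^*\Omega)\leq P(U)-\int_U h.
\end{equation}

\subsection{The singular set}\label{subsec.sing}
In this subsection we assume that $\partial\Omega$ has singular points, so that $n\geq 8$. Let $b$ be the signed distance to $\partial\Omega$, positive in $\Omega$. For small $\sigma>0$, call $y\in\partial\Omega$ \emph{$\sigma$-regular} if $b$ is smooth on $B_\sigma(y)$ and $|\nabla^2b|\leq 1/\sigma$ there. Let $S_\sigma\subset\partial\Omega$ be the set of all other points. These sets increase with $\sigma$. Constants $C$ may depend on $V,g,h,\Omega$, but never on $\sigma$.

The next estimate is of the type proved by Cheeger--Naber \cite{CN}. The version we need follows from a well-known compactness argument.

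\begin{lemm}\label{lemm.cover}
For $\rho\geq\sigma$ and $x\in V$, a $\sigma$-separated subset of $S_\sigma\cap B_\rho(x)$ has at most $C(\rho/\sigma)^{n-7}$ points.
\end{lemm}
\begin{proof}
We first show that there are $\theta,\rho_0>0$ such that, for $y\in\partial\Omega$ and $\rho\leq\rho_0$, the set $S_{\theta\rho}\cap B_\rho(y)$ is covered by balls centered on $\partial\Omega$ whose radii satisfy
\[
\theta\rho\leq\rho_i\leq\rho/2,\qquad\sum_i\rho_i^{n-7}\leq\rho^{n-7}.
\]
Otherwise there are counterexamples with $\theta_k,\rho_k\to 0$, and we pass to a limit $\Omega_\infty$ as in (R2). Its singular set in $\overline B_1$ is compact and $\cH^{n-7}$-null. Cover it by finitely many open balls centered on $\partial\Omega_\infty$, with radii $t_i\leq 1/4$ and $\sum(2t_i)^{n-7}\leq 1$. Near the rest of $\partial\Omega_\infty\cap\overline B_1$ the convergence is smooth, so the corresponding points of $\partial\Omega$ are $\theta_k\rho_k$-regular for large $k$. Balls of radii $2t_i\rho_k$ then give the required cover, a contradiction.

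It suffices to prove the lemma when $x\in\partial\Omega$ and $\rho\leq\rho_0$. Start with $B_\rho(x)$, and repeatedly replace any ball of radius at least $\sigma/\theta$ by the cover just found. This ends with a cover of $S_\sigma\cap B_\rho(x)$ by balls with radii in $[\sigma,\sigma/\theta)$ and $\sum\rho_i^{n-7}\leq\rho^{n-7}$. There are at most $(\rho/\sigma)^{n-7}$ such balls, and each contains at most $C$ points of a $\sigma$-separated set.
\end{proof}

Put $\delta=\dist(\cdot,S_\sigma)$. For a tangent hyperplane $P$, let $\tr_P$ denote the trace over $P$.

\begin{lemm}\label{lemm.v}
For small $\sigma$ there is $v\in C^\infty(V)$ with $|v|\leq C\sigma^2$, $|\nabla v|\leq C\sigma$ and $|\nabla^2v|\leq C$, such that for every tangent hyperplane $P$,
\[
\tr_P\nabla^2v\geq-C\sigma^4\ \text{ on }V,\qquad\tr_P\nabla^2v\geq 1\ \text{ on }\{\delta\leq 10\sigma\}.
\]
\end{lemm}
\begin{proof}
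Let $\{x_i\}$ be a maximal $\sigma$-separated subset of $S_\sigma$, and put $r_i=\dist(\cdot,x_i)$. Fix $\rho_1>0$, independent of $\sigma$, so that on $B_{\rho_1}(x_i)\Subset\mathring V$ the function $r_i^2/2$ is smooth, has bounded Hessian, and satisfies $\tr_P\nabla^2(r_i^2/2)\geq n-2$. Put
\[
t_i=r_i^2/\sigma^2,\qquad v_i=-\sigma^2(1+t_i)^{-(n-5)/2}.
\]
On this ball we have
\[
\nabla^2v_i=(n-5)(1+t_i)^{-(n-3)/2}\Big(\nabla^2(r_i^2/2)-(n-3)\frac{t_i}{1+t_i}\nabla r_i\otimes\nabla r_i\Big).
\]
Therefore
\begin{equation}\label{eq.vi}
\tr_P\nabla^2v_i\geq(n-5)(1+t_i)^{-(n-3)/2}>0.
\end{equation}
Also $|\nabla^\ell v_i|\leq C\sigma^{2-\ell}(1+r_i/\sigma)^{5-n}$ for $\ell=0,1,2$. Summing over dyadic annuli, Lemma \ref{lemm.cover} gives
\[
\sum_i(1+r_i/\sigma)^{5-n}\leq C\sum_{j\geq 0}2^{j(n-7)}2^{j(5-n)}\leq C.
\]

Let $\chi$ be a fixed cutoff that equals $1$ on $[0,\rho_1/2]$ and is supported in $[0,\rho_1)$. There are at most $C\sigma^{7-n}$ indices $i$, and $\chi(r_i)v_i$ has $C^2$ norm at most $C\sigma^{n-3}$ on $\{r_i\geq\rho_1/2\}$. So the cutoff regions contribute $O(\sigma^4)$ to the $C^2$ norm of $\sum\chi(r_i)v_i$. Where $\delta\leq 10\sigma$, some $r_i$ is at most $12\sigma$, and the right side of \eqref{eq.vi} is at least a positive dimensional constant. Thus we can take $v$ to be a fixed multiple of $\sum\chi(r_i)v_i$.
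\end{proof}

\section{Smoothing a $\mu$-bubble}\label{sec.smooth}

We keep the notation of Section \ref{sec.bubble} and put $\Lambda=2\sup_\Omega|h|+5$.

\begin{prop}\label{prop.smooth}
For every $\ep>0$ there are a domain $D\subset\overline\Omega$ with $K\subset\mathring D$ and a partition $\partial D=\partial_0D\sqcup\partial_1D$ into Borel sets such that:
\begin{enumerate}
\item $H\geq-h-\ep$ on $\partial_0D$, and $H\geq\Lambda$ on $\partial_1D$;
\item every Lipschitz function $\psi\geq 0$ on $D$ satisfies
\[
\int_{\partial_0D}\psi\leq\int_D\big((1+\ep)|\nabla\psi|-(h-\ep)\psi\big)+2\int_{\partial_1D}\psi.
\]
\end{enumerate}
\end{prop}

If $\partial\Omega$ is smooth, take $D=\overline\Omega$ and $\partial_1D=\emptyset$. Then (2) follows from \eqref{eq.onesided} with $U=\Omega\cap\{\psi>t\}$ and the coarea formula. For the rest of the section we assume that $\partial\Omega$ is singular. We write $o(1)$ for quantities that tend to zero uniformly as $\sigma\to 0$.

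\subsection{Moving the boundary inwards}
With $v$ as in Lemma \ref{lemm.v}, define
\[
w=\sigma^{3/2}+3\Lambda v,\qquad f=b-w,\qquad D'=\{f\geq 0\},\qquad\Sigma'=\{f=0\}.
\]
Then $w=(1+o(1))\sigma^{3/2}$, $|\nabla w|\leq C\sigma$ and $|\nabla^2w|\leq C$. For small $\sigma$, the set $D'$ is a compact subset of $\Omega$, and $f>\sigma$ on $K$.

If $F$ is smooth and $\nabla F\neq 0$, we write
\[
H_F=-|\nabla F|^{-1}\tr_{\nabla F^\perp}\nabla^2F.
\]
This is the mean curvature of the boundaries of the superlevel sets of $F$.

\begin{lemm}\label{lemm.barrier}
For each $x_0\in\Sigma'$ there is a smooth function $F\geq f$, defined near $x_0$, with $F(x_0)=0$, $\nabla F(x_0)\neq 0$ and
\[
H_F(x_0)\geq-h(x_0)-o(1).
\]
If $\delta(x_0)\leq 10\sigma$, then also $H_F(x_0)>2\Lambda$.
\end{lemm}
\begin{proof}
Put $s=w(x_0)=b(x_0)$, and let $y\in\partial\Omega$ be a nearest point to $x_0$. The ball $B_s(x_0)\subset\Omega$ touches $\partial\Omega$ at $y$. By (R1), $y$ is regular, so $b$ is smooth near $y$. The principal curvatures at $y$ are at most $2/s$, and their sum is $-h(y)$. Hence, at $y$,
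\begin{equation}\label{eq.b}
|\nabla^2b|\leq C/s,\qquad\nabla^2b(\nabla b,\cdot)=0,\qquad\Delta b=h.
\end{equation}

Use normal coordinates centered at $x_0$, and write $y=se$ with $|e|=1$. Extend $e$ to a unit vector field $E$ by radial parallel transport. Define
\[
T(x)=\exp_x(w(x)E(x)),\qquad F=b\circ T.
\]
Then $T(x_0)=y$, so $F$ is smooth near $x_0$ and vanishes at $x_0$. Since $b$ is $1$-Lipschitz, $F\geq b-w=f$.

The remainder $\mathcal R(x,t)=\exp_x(tE(x))-x-te$ is smooth, with uniform bounds. It vanishes when $x=0$ or $t=0$, and $\partial_t\partial_x\mathcal R(0,0)=0$. Therefore the coordinate derivatives of $T$ at $x_0$ are
\[
DT(u)=u+\langle\nabla w,u\rangle e+O(s^2)|u|,\qquad D^2T=(\nabla^2w)\,e+O(s).
\]
At $y$ we have $\nabla b=-e$ and $g_{ij}=\delta_{ij}+O(s^2)$, and the Christoffel symbols are $O(s)$. By the chain rule and \eqref{eq.b},
\[
\nabla F(x_0)=-e+O(\sigma),\qquad\nabla^2F(x_0)=\nabla^2b(y)-\nabla^2w(x_0)+O(s).
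\]
Here $\nabla^2b(y)$ is viewed as a bilinear form on $\RR^n$. The term $\langle\nabla w,u\rangle e$ does not contribute to it, because $\nabla^2b(e,\cdot)=0$.

The Euclidean trace of $\nabla^2b(y)$ is $h(y)+O(s)$. The unit normal $\mathbf n$ of $P=\nabla F(x_0)^\perp$ is $-e+O(\sigma)$. Using \eqref{eq.b} again, we get $\nabla^2b(\mathbf n,\mathbf n)=O(\sigma^2/s)=O(\sigma^{1/2})$. Thus
\[
H_F(x_0)=-h(x_0)+\tr_P\nabla^2w+O(\sigma^{1/2}).
\]
Both assertions now follow from Lemma \ref{lemm.v} and $|h|\leq\Lambda/2$.
\end{proof}

Consider the open set
\[
\mathcal G=\{|b|<\sigma/2,\ \delta>2\sigma\}.
\]
Each of its points lies within $\sigma/2$ of a $\sigma$-regular point. So $b$ and $f$ are smooth on $\mathcal G$, with $|\nabla^2b|\leq 1/\sigma$ and $\nabla f\neq 0$. At a point $x_0\in\Sigma'\cap\mathcal G$, the function $F-f$ has a local minimum. Hence $H_f(x_0)\geq H_F(x_0)$, and both bounds in Lemma \ref{lemm.barrier} hold for $H_f$.

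\subsection{Rounding the corners}
Call a smooth function $G$ \emph{$\Lambda$-convex} if $\tr_P\nabla^2G\geq\Lambda|\nabla G|$ for all tangent hyperplanes $P$. This is a variant of the $(n-1)$-plurisubharmonicity of Harvey--Lawson \cite{HL}. Sums of $\Lambda$-convex functions are $\Lambda$-convex, and their regular sublevel sets have $H\geq\Lambda$. Put $\Theta(t)=e^{-1/t}$ for $t>0$ and $\Theta(t)=0$ for $t\leq 0$.

\begin{lemm}\label{lemm.convex}
Suppose that $F$ is smooth near a compact set $Q$, and that $F\geq 0$, $\nabla F\neq 0$ and $H_F>\Lambda$ on $Q$. Then $\Theta(\eta-F)$ is $\Lambda$-convex on $Q$ for all small $\eta>0$.
\end{lemm}
\begin{proof}
Where $F\geq\eta$, all derivatives vanish. Elsewhere $t=\eta-F\in(0,\eta]$, and we need
\[
\frac{\Theta''(t)}{\Theta'(t)}\,|(\nabla F)^P|^2-\tr_P\nabla^2F\geq\Lambda|\nabla F|,
\]
where $(\nabla F)^P$ is the projection to $P$. For $P$ in a fixed neighborhood of $\nabla F^\perp$, the second term alone suffices. For all other $P$, the quantity $|(\nabla F)^P|$ has a positive lower bound, and $\Theta''/\Theta'=t^{-2}-2t^{-1}$ tends to $\infty$ as $t\to 0$.
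\end{proof}

\begin{lemm}\label{lemm.round}
For small $\sigma$ there are a domain $D\subset D'$ with $K\subset\mathring D$ and a constant $c'\in(0,\sigma^2)$ such that:
\begin{enumerate}
\item $H\geq\Lambda$ on $\partial D\cap\{\delta\leq 9\sigma\}$;
\item in the region $\{\delta>6\sigma\}$, the domain $D$ coincides with $\{f\geq c'\}$, and $H\geq-h-o(1)$ on $\partial D$.
\end{enumerate}
\end{lemm}
\begin{proof}
Fix $\sigma$. For $x_0\in\Sigma'\cap\{\delta\leq 5\sigma\}$, take $F$ from Lemma \ref{lemm.barrier} and put $\hat F=F+\dist(\cdot,x_0)^4$. Choose a small closed ball $B\subset\{\delta<6\sigma\}\setminus K$ about $x_0$ on which $\nabla\hat F\neq 0$ and $H_{\hat F}>\Lambda$. We have $\hat F\geq 0$ on $B\cap D'$ and $\hat F>0$ on $\partial B\cap D'$. So for small $\eta$, the function $\Theta(\eta-\hat F)$ extends by zero to a smooth $\Lambda$-convex function on $D'$, which is positive at $x_0$. By compactness, a finite sum $G_1$ of such functions is positive on $\Sigma'\cap\{\delta\leq 5\sigma\}$. It vanishes on $K$ and on $\{\delta\geq 6\sigma\}$.

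Next choose a smooth function $\xi:V\to[0,1]$ with $\xi=1$ on $\{\delta\leq 3\sigma\}$ and $\xi=0$ on $\{\delta\geq 4\sigma\}$. By continuity and the bounds on $H_f$ along $\Sigma'\cap\mathcal G$, there is $\tau\in(0,\sigma^2)$ such that
\begin{align*}
H_{f+\tau\xi}&>\Lambda&&\text{on }\{0\leq f\leq\tau,\ 3\sigma\leq\delta\leq 9\sigma\},\\
H_f&\geq-h-o(1)&&\text{on }\{0\leq f\leq\tau,\ \delta\geq 3\sigma\}.
\end{align*}
For $0<\eta<\tau$, define $G_0=\Theta(\eta-f-\tau\xi)$ on $D'$. Its support lies in $\{f\leq\eta,\ \delta\geq 3\sigma\}\subset\mathcal G$, so it is smooth. It vanishes on $K$ and is positive on $\Sigma'\cap\{\delta\geq 4\sigma\}$. By Lemma \ref{lemm.convex}, we can choose $\eta$ so that $G_0$ is $\Lambda$-convex on $D'\cap\{\delta\leq 9\sigma\}$.

The sum $G=G_0+G_1$ is positive on $\Sigma'$. Choose a regular value $c>0$ of $G$ that is smaller than $\min_{\Sigma'}G$ and $\Theta(\eta)$, and put
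\[
D=\{x\in D':G(x)\leq c\}.
\]
This set is disjoint from $\Sigma'$, so it is a domain with boundary $\{G=c\}$. It contains $K$ in its interior. Since $G$ is $\Lambda$-convex where $\delta\leq 9\sigma$, (1) holds. Where $\delta>6\sigma$ we have $G=\Theta(\eta-f)$, so (2) holds with $c'=\eta-\Theta^{-1}(c)$.
\end{proof}

\subsection{The trace inequality}

\begin{proof}[Proof of Proposition \ref{prop.smooth}]
Take $D$ from Lemma \ref{lemm.round}, and put $\partial_0D=\partial D\cap\{\delta>8\sigma\}$. Then (1) holds for small $\sigma$.

Choose a smooth cutoff $\zeta:V\to[0,1]$ with $|\nabla\zeta|\leq C/\sigma$ that equals $1$ on $\{|b|\leq\sigma/4,\ \delta\geq 8\sigma\}$ and is supported in $\mathcal G\cap\{\delta>7\sigma\}$. Define
\[
\Xi=(w+c')\,\zeta\,\nabla b,\qquad\Phi(x)=\exp_x(-\Xi(x)).
\]
Since $|\nabla^2b|\leq 1/\sigma$ on $\mathcal G$, we have $|\Xi|+|\nabla\Xi|\leq C\sigma^{1/2}$. Thus $\Phi$ is a diffeomorphism of $V$ that tends to the identity in $C^1$ as $\sigma\to 0$. On $D\cap\{\zeta>0\}$ we have $b\geq w+c'$, with equality on $\partial_0D$. Hence $\Phi(D)\subset\overline\Omega$, and $\Phi$ maps $\partial_0D$ into the regular part of $\partial\Omega$.

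Apply \eqref{eq.onesided} to $U=\Phi(\mathring D\cap\{\psi>t\})$. The set $\partial^*U\cap\partial^*\Omega$ contains $\Phi(\partial_0D\cap\{\psi>t\})$. Pull the inequality back by $\Phi$ and integrate over $t>0$. The coarea formula gives
\[
(2-o(1))\int_{\partial_0D}\psi\leq(1+o(1))\Big(\int_D|\nabla\psi|+\int_{\partial D}\psi\Big)-\int_D(h-o(1))\psi.
\]
Move the integral over $\partial_0D$ on the right to the left side. Since $h$ is bounded on $\Omega$, this gives (2) for small $\sigma$.
\end{proof}

\section{Proof of Theorem \ref{thm.double}}\label{sec.double}

We begin with a local statement. For $n\leq 7$ this is essentially the argument of \cite[\S 3]{WZ1} and \cite[\S 2]{Chen}.

\begin{prop}\label{prop.local}
Let $(V^n,g)$, $n\geq 3$, be a compact manifold with boundary, with $R_g>0$. Suppose that $h\in C^\infty(\mathring V)$ tends to $+\infty$ at $\partial V$, and that
\begin{equation}\label{eq.h}
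R_g+\tfrac{n}{n-1}h^2-2|\nabla h|>0\quad\text{on }\{h\geq 0\}.
\end{equation}
Then every compact set $K\subset\{h<0\}$ lies in the interior of a domain $D\subset\mathring V$ that has a conformal metric with $R>0$ and $H>0$. The double of $D$ admits a metric of positive scalar curvature.
\end{prop}
\begin{proof}
The change of $h$ in Proposition \ref{prop.exist} does not affect \eqref{eq.h}. Take $\Omega$ from that proposition and, for $\ep\in(0,1)$, take $D$ from Proposition \ref{prop.smooth}. Put
\[
a=\tfrac{4(n-1)}{n-2},\qquad h^+=\max\{h,0\},\qquad k=h^++2\ep.
\]
We have $H-\ep\geq-k$ on $\partial_0D$ and $H-\ep\geq 2k$ on $\partial_1D$. For $\varphi\in C^\infty(D)$, the trace inequality with $\psi=k\varphi^2$ gives
\begin{align*}
-2\int_{\partial D}(H-\ep)\varphi^2
&\leq\int_D\Big(2(1+\ep)|\nabla h^+|\varphi^2+4(1+\ep)k|\varphi||\nabla\varphi|-2(h-\ep)k\varphi^2\Big)\\
&\leq\int_D\Big(a|\nabla\varphi|^2+\big(2|\nabla h^+|-(2-\tfrac4a)(h^+)^2+C\ep\big)\varphi^2\Big),
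\end{align*}
where $C$ does not depend on $\ep$. Note that $2-4/a=n/(n-1)$. By \eqref{eq.h} and $R_g>0$, the function $R_g+\frac n{n-1}(h^+)^2-2|\nabla h^+|$ is at least some $2\lambda_0>0$ almost everywhere on $\overline\Omega$. So for small $\ep$,
\[
\int_D\big(a|\nabla\varphi|^2+R_g\varphi^2\big)+2\int_{\partial D}(H-\ep)\varphi^2\geq\lambda_0\int_D\varphi^2.
\]

On each component of $D$, the first eigenfunction $u>0$ of this form satisfies
\[
-a\Delta u+R_gu=\lambda u,\qquad a\,\partial_\nu u+2(H-\ep)u=0,
\]
with $\lambda\geq\lambda_0$. The metric $u^{4/(n-2)}g$ has scalar curvature $\lambda u^{-4/(n-2)}>0$ and mean curvature $\ep u^{-2/(n-2)}>0$. The last assertion is the doubling theorem of Gromov--Lawson \cite[Theorem 5.7]{GL80}.
\end{proof}

On a complete non-compact $(Y,g)$, fix a smooth proper function $\rho\geq 0$ with $|\nabla\rho|\leq 1$.

\begin{proof}[Proof of Theorem \ref{thm.double}]
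Suppose that the given compact set lies in $\{\rho\leq t_0\}$. Let $\chi$ be a smooth cutoff that equals $1$ on $(-\infty,t_0]$ and $0$ on $[t_0+1,\infty)$. For a large regular value $t_1$ of $\rho$, put
\[
V=\{\rho\leq t_1\},\qquad h=\frac{2}{t_1-\rho}-\frac{4\chi(\rho)}{t_1-t_0}.
\]
Then $h<0$ where $\rho\leq t_0$, and $2|\nabla h|\leq h^2$ where $\rho\geq t_0+1$. On the fixed compact set $\{t_0\leq\rho\leq t_0+1\}$, we have $|\nabla h|\to 0$ uniformly as $t_1\to\infty$. So \eqref{eq.h} holds for large $t_1$, and Proposition \ref{prop.local} applies.
\end{proof}

When the scalar curvature is uniformly positive, we can also double a distant band.

\begin{lemm}\label{lemm.band}
Let $(Y^n,g)$, $n\geq 3$, be complete and non-compact with $R_g\geq 1$, and let $Q\subset Y$ be compact. There are domains $Y_0$ and $D$ such that $Q\subset\mathring Y_0$, $\partial Y_0\subset\mathring D$, $D\cap Q=\emptyset$, and the double of $D$ admits a metric of positive scalar curvature.
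\end{lemm}
\begin{proof}
Put $\ell=1+2\pi$. Choose $t_0>\ell+\max_Q\rho$ so that $t_0$ and $t_0\pm\ell$ are regular values of $\rho$. On $V=\{|\rho-t_0|\leq\ell\}$, let
\[
h=\tan\big(\tfrac14(|\rho-t_0|-1)\big)\quad\text{where }|\rho-t_0|\geq\tfrac12,
\]
and extend $h$ to be smooth and negative where $|\rho-t_0|<\frac12$. On $\{h\geq 0\}$ we have $2|\nabla h|\leq\frac12(1+h^2)$, so \eqref{eq.h} holds. Put $Y_0=\{\rho\leq t_0\}$ and apply Proposition \ref{prop.local} with $K=\partial Y_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro.dom}]
We may assume that $Y$ is non-compact. By Theorem \ref{thm.double}, there is a connected domain $D$ whose double $W$ has positive scalar curvature, such that $f$ is locally constant near $Y\setminus\mathring D$. Let $F=f$ on the first copy of $D$. Map the second copy to a star-shaped tree, by sending a collar of each boundary component onto its own edge and the rest to the center. Then map the tree to $Z$, using paths from a base point to the points of $f(\partial D)$. The second copy factors through a $1$-complex, so it contributes nothing to $H_n(Z,f(\partial D))=H_n(Z)$. Thus $F_*[W]=f_*[Y]$.
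\end{proof}

\section{Proof of Theorem \ref{thm.main}}\label{sec.main}

Put $Y=N\# X$ and $\Gamma=\pi_1(N)$. Triangulate $N$, and form the connected sum inside an $n$-simplex. The $(n-1)$-skeleton of $N$ is then a closed subset of $Y$. Let $c:Y\to N$ be the map that collapses $X$. It is the identity on this skeleton, and it is constant on the $X$ side of the neck. We pull back local systems by $c$. If $W$ is the double of a domain $D\subset Y$, we write $i_1,i_2:D\to W$ for the two inclusions and $q:W\to D$ for the folding map.

\subsection{Positive scalar curvature}
Assume that $R_g>0$.

Suppose first that $\hd\Gamma=n$, so that $N$ is closed. If $Y$ is closed, put $W=Y$ and $F=c$. Otherwise, use Theorem \ref{thm.double} to find $D$ such that $c$ is constant outside a compact subset of $\mathring D$. Let $W$ be its double, and let $F$ be $c$ on the first copy and constant on the second. In both cases $F:W\to N$ has degree one modulo $2$. This contradicts Proposition \ref{prop.vanish} with $k=n$ and $A=\ZZ/2$.

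Suppose next that $\hd\Gamma=n-1$, so that $N$ and $Y$ are non-compact. Choose a non-zero class $\alpha\in H_{n-1}(N;A)$ and represent it by a simplicial cycle $z$. The support of $z$ is a compact subset of $Y$, so it lies in a domain $D$ as in Theorem \ref{thm.double}. The map $c\circ q:W\to N$ sends $[i_1z]$ to $\alpha$. This contradicts Proposition \ref{prop.vanish} with $k=n-1$, and proves (1).

\subsection{Uniformly positive scalar curvature}
Assume that $R_g\geq 1$. By (1), it is enough to exclude $\hd\Gamma=n-2$. In that case $N$ and $Y$ are non-compact. By Lemma \ref{lemm.coind}, there is a non-zero class $\alpha\in H_{n-2}(N;A)$ with $A=I^\Gamma$. The twist $A^{\mathrm{or}}$ of $A$ by the orientation character is again coinduced. Poincar\'e duality and Shapiro's lemma give, for locally finite homology,
\[
H^{\mathrm{lf}}_{n-2}(N;A)=H^2(N;A^{\mathrm{or}})=H^2(\Gamma;A^{\mathrm{or}})=0.
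\]
So a simplicial cycle representing $\alpha$ bounds a locally finite simplicial $(n-1)$-chain. This chain lies in the $(n-1)$-skeleton, and hence in $Y$. We conclude that there are a domain $Q\subset Y$ and a class in $H_{n-2}(Q;A)$ that maps to $\alpha$ under $c$ and to zero in $H^{\mathrm{lf}}_{n-2}(Y;A)$.

Take $Y_0$ and $D$ from Lemma \ref{lemm.band}, and put $\Sigma=\partial Y_0$. Triangulate $Y$ so that $Q$, $Y_0$ and $D$ are subcomplexes. Our class is represented by a simplicial cycle $z$ in $Q$, and $z=\partial\beta$ for a locally finite simplicial chain $\beta$. For a subcomplex $E$, let $\beta_E$ be the part of $\beta$ carried by the simplices of $E$. Then
\[
z'=z-\partial\beta_{Y_0}
\]
is the slice of $\beta$ along $\Sigma$. It is a cycle in $\Sigma$ that is homologous to $z$ in $Y$, so $c_*[z']=\alpha$.

Since $D$ misses $z$, the boundary of $\beta_D$ lies in $\partial D$. Therefore
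\[
\hat\beta=i_1\beta_D-i_2\beta_D
\]
is an $(n-1)$-cycle in the double $W$, with coefficients in $(c\circ q)^*A$. Let $\theta:W\to S^1$ wrap a collar of $i_1(\Sigma)$ once around the circle and be constant elsewhere. The cap product of $[\hat\beta]$ with the pullback of the generator of $H^1(S^1;\ZZ)$ is the slice of $\hat\beta$ along $i_1(\Sigma)$, namely $\pm[i_1z']$. Put
\[
F=(c\circ q,\theta):W\to N\times S^1.
\]
Capping $F_*[\hat\beta]$ with the same generator and projecting to $N$ gives $\pm\alpha$. Hence $F_*[\hat\beta]\neq 0$ in $H_{n-1}(N\times S^1;A)$. Since $\hd(\Gamma\times\ZZ)\leq n-1$, this contradicts Proposition \ref{prop.vanish}, and proves (2).

\subsection{Rigidity}
Assume that $R_g\geq 0$ and $\hd\Gamma\geq n-1$. By Kazdan's theorem \cite{Kazdan}, either $g$ is Ricci flat or $Y$ has a complete metric of positive scalar curvature. By (1), $g$ is Ricci flat.

Homology commutes with direct limits, so some finitely generated subgroup $\Gamma_0\subset\Gamma\subset\pi_1(Y)$ has $\hd\Gamma_0\geq n-1$. It is virtually nilpotent by the theorems of Milnor and Gromov \cite{Milnor,Growth}. It is also torsion-free, so its Hirsch length equals $\hd\Gamma_0$. Thus it contains a nilpotent orientation-preserving subgroup $\Gamma_1$ of Hirsch length exactly $n-1$. The corresponding cover $N_1$ of $N$ is oriented, and is homotopy equivalent to a closed nilmanifold of dimension $n-1$.

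We claim that $N_1$ has at least two ends. Represent a generator of $H_{n-1}(N_1;\ZZ)$ by a closed oriented hypersurface $\Sigma$. It maps to the nilmanifold with degree $\pm1$, so $H_1(\Sigma;\QQ)\to H_1(N_1;\QQ)$ is onto. Every loop in $\Sigma$ can be pushed off $\Sigma$. So the dual class of $\Sigma$ is a non-zero element in the kernel of $H^1_c(N_1;\QQ)\to H^1(N_1;\QQ)$, which proves the claim.

The induced cover $Y_1$ of $Y$ is $N_1$ with copies of $X$ attached, so it also has at least two ends. By the splitting theorem \cite{CG}, $Y_1=\RR\times Y_2$ isometrically, with $Y_2^{n-1}$ closed and Ricci flat. Again by \cite{CG}, $\pi_1(Y_2)$ is virtually $\ZZ^j$, where $\RR^j$ is the Euclidean factor of the universal cover of $Y_2$. As $\pi_1(Y_2)$ surjects onto $\Gamma_1$, we have $j=n-1$. Hence $g$ is flat. This completes the proof of Theorem \ref{thm.main}. \qed

\section{Complements of closed sets}\label{sec.compl}

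Chen--Chu--Zhu \cite{CCZ2} considered the complement of a disjoint union of closed incompressible aspherical submanifolds, of positive codimension, in a closed aspherical manifold. They excluded complete metrics of positive scalar curvature for $n=3,4$, and in some cases for $n=5$. The fundamental groups of such submanifolds have infinite index, and this condition alone suffices in all dimensions.

\begin{theo}\label{thm.compl}
Let $N^n$, $n\geq 3$, be closed, connected and aspherical, and let $S\subset N$ be closed and non-empty. Suppose that $S$ has an open neighborhood $U$ such that the fundamental group of each component of $U$ has image of infinite index in $\pi_1(N)$. Then $N\setminus S$ has no complete metric of positive scalar curvature.
\end{theo}
\begin{proof}
Since $S$ is compact, we may assume that $U$ has finitely many components $U_i$. Let $N_i\to N$ be the cover corresponding to the image of $\pi_1(U_i)$. Each $N_i$ is an open aspherical manifold, so its homology vanishes in degrees at least $n$, with any local coefficients. Form $B$ from $N\times\{0,1\}$ by attaching each $N_i\times[0,1]$ along the covering map at both ends. Then $B$ is aspherical \cite[Theorem 1B.11]{Hatcher}. By the Mayer--Vietoris sequence, $\hd\pi_1(B)\leq n$ and
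\[
[N\times\{0\}]+[N\times\{1\}]\neq 0\in H_n(B;\ZZ/2).
\]

Suppose that $N\setminus S$ has a complete metric of positive scalar curvature. Apply Theorem \ref{thm.double} to each of the finitely many components that meet $N\setminus U$. This gives a domain $D\subset N\setminus S$ with $N\setminus U\subset\mathring D$, whose double
\[
W=(D\times\{0,1\})\cup(\partial D\times[0,1])
\]
has positive scalar curvature. The set $E=N\setminus\mathring D$ lies in $U$, and each $U_i$ lifts to $N_i$. We thus obtain a map $(N\times\{0,1\})\cup(E\times[0,1])\to B$. In its source, $W$ is homologous modulo $2$ to $N\times\{0,1\}$, since their difference bounds $E\times[0,1]$. So $[W]$ has non-zero image in $H_n(B;\ZZ/2)$, which contradicts Proposition \ref{prop.vanish}.
\end{proof}

\end{document}
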